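\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\oi}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\bt}{{\boldsymbol\tau}}
\newcommand{\dl}{\delta_{\mathrm{line}}}

\title[Riemannian Hausdorff measures of Anosov limit sets]{Patterson--Sullivan measures as Riemannian Hausdorff measures for Anosov subgroups of $\SL_3(\R)$}
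\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider Zariski dense Anosov subgroups of $\SL_3(\R)$ whose limit set in the projective plane has dimension $s>1$. For an open and dense set of them, we prove that the $s$-dimensional Hausdorff measure of the limit set for the Riemannian metric is positive, finite, and comparable to a Patterson--Sullivan measure. For groups with algebraic entries we identify the obstruction. The measure is positive if the critical exponents of stabilizers of lines have supremum less than $s-1$, and it is zero if the supremum is greater than $s-1$.
\end{abstract}

\maketitle

\section{Introduction}

Sullivan proved that the Patterson--Sullivan measure of a convex cocompact Kleinian group is the Hausdorff measure of its limit set for the round metric \cite{Su}. Dey, Kim and Oh \cite{DKO}, following Dey and Kapovich \cite{DK}, extended this to Anosov subgroups of higher rank groups; see also \cite{KO}. They work with premetrics built from the Gromov product, for which the group acts conformally. For the Riemannian metric on the flag variety the action is not conformal, and \cite[Theorem 1.7]{DKO} gives only bounds on the dimension. In $\SL_3(\R)$ the dimension has been computed by Li, Pan and Xu \cite{LPX}. In this paper we go from the dimension to the measure, and prove Sullivan's theorem for the Riemannian metric in this setting.

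For $g\in\SL_3(\R)$, let $\mu(g)=(\la_1,\la_2,\la_3)$ be the logarithms of its singular values in decreasing order. Put
$$\alpha_1=\la_1-\la_2,\qquad \alpha_2=\la_2-\la_3,\qquad \rho=\alpha_1+\alpha_2 .$$
For a linear form $\phi$ we write $\phi(g)=\phi(\mu(g))$. For a discrete group $H$, let $\delta_\phi(H)$ be the abscissa of convergence of $t\mapsto\sum_{h\in H}e^{-t\phi(h)}$. A finitely generated group $\Ga<\SL_3(\R)$ is \emph{Anosov} if $\alpha_1(\ga)\ge c|\ga|-C$ for some $c,C>0$, where $|\cdot|$ is a word length. Let $\La\subset\PP^2=\PP(\R^3)$ be its limit set.

Throughout, $\Ga$ is Zariski dense and Anosov, and $\delta_{\alpha_1}(\Ga)>1$. There is then a unique $s>1$ such that
$$\psi=\alpha_1+(s-1)\rho\qquad\text{satisfies}\qquad \delta_\psi(\Ga)=1 .$$
This $s$ is the affinity exponent. By \cite{PSW2,LPX}, our assumption is equivalent to $\dim\La>1$, and $\dim\La=s$. Let $\nu$ be the $(\Ga,\psi)$-Patterson--Sullivan measure, regarded as a measure on $\La$. Let $\cH^s$ be the $s$-dimensional Hausdorff measure of the Riemannian metric on $\PP^2$.

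\subsection*{Hausdorff measures and stabilizers of lines}
Define
$$\dl=\sup\{\delta_\rho(\operatorname{Stab}_\Ga\ell):\ \ell\text{ a line in }\PP^2\}.$$

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item Suppose that $\Ga$ has algebraic entries and $\dl<s-1$. Then there is $C\ge1$ such that
\begin{equation}\label{sull}
C^{-1}\nu\le\cH^s|_\La\le C\nu\qquad\text{and}\qquad \nu(B(x,r))\le Cr^s
\end{equation}
for all $x\in\La$ and $r>0$. In particular $0<\cH^s(\La)<\infty$.
\item If $\dl>s-1$, then $\cH^s(\La)=0$.
\end{enumerate}
\end{theorem}

The form $\psi$ is not symmetric. By \cite[Theorem 1.3]{DKO}, $\nu$ is therefore \emph{not} comparable to a Hausdorff measure of its own conformal premetric. It is the Riemannian metric that recovers $\nu$.

\subsection*{Typical representations}
An Anosov subgroup of $\SL_3(\R)$ is virtually free or virtually a surface group \cite{CT}. The next theorem has no arithmetic hypothesis.

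\begin{theorem}\label{generic}
Let $\Sigma$ be a non-abelian free group of finite rank or the fundamental group of a closed orientable hyperbolic surface. Among the Zariski dense Anosov representations $\Sigma\to\SL_3(\R)$ with $s>1$, those satisfying \eqref{sull} contain an open and dense subset.
\end{theorem}

For example, embed a cocompact Fuchsian group in the upper left corner of $\SL_3(\R)$. Its small irreducible deformations have as limit sets Jordan curves of dimension close to $3/2$ \cite{LPX}. For an open and dense set of these deformations, the curve has positive and finite Hausdorff measure in its dimension.

\begin{remark}
Case (2) of Theorem \ref{main} occurs. Take a Schottky group $H*\mathbb Z<\SL_2(\R)$ in which $H$ has critical exponent greater than $1/2$. In the corner of $\SL_3(\R)$ it has $1<s<3/2$. Perturb the last generator to make the group Zariski dense. Then $H$ still preserves a line, and $\dl>1/2>s-1$ by continuity of $s$.
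\end{remark}

\subsection*{Projections and slices}
The proof controls every projection from a limit point and every slice.

\begin{theorem}\label{slices}
\leavevmode
\begin{enumerate}
\item Let $\Ga$ be as in Theorem \ref{main}(1), or lie in the open dense set of Theorem \ref{generic}. For every $V\in\La$ and compact $F\subset\La-\{V\}$, the radial projection of $\nu|_F$ from $V$ has bounded density. Every line meets $\La$ in a set of upper box dimension at most $s-1$.
\item If $\Ga$ has algebraic entries, then every line meets $\La$ in a set of upper box dimension at most $\max\{s-1,\dl\}$.
\end{enumerate}
\end{theorem}

\subsection*{Earlier work}
The dimension formula of \cite{LPX} builds on the work of B\'ar\'any, Hochman and Rapaport on planar self-affine sets \cite{BHR}, which has now been extended to all dimensions \cite{LPZ}. These entropy methods lose a factor $r^{-\e}$ at scale $r$, and so they do not decide whether the Hausdorff measure is positive. For planar self-affine sets, positivity was characterized by B\'ar\'any, K\"aenm\"aki and Yu in dimension at most one \cite{BKY}. In dimension greater than one, B\'ar\'any \cite{Ba} showed that it is equivalent to boundedness of the densities of certain projections. Section \ref{sec:haus} adapts his criterion to our setting; the main work is to verify it. The slicing bounds are analogues of the theorems of Shmerkin \cite{Sh} and Wu \cite{Wu}. To our knowledge, no Zariski dense Anosov subgroup of $\SL_3(\R)$ with $s>1$ was previously known to satisfy $\cH^s(\La)>0$.

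We do not decide the borderline case $\dl=s-1$, and we do not know whether algebraicity can be removed from Theorem \ref{main}(1).

\subsection*{On the proof of Theorem \ref{main}}
Pulling back a small ball by $\Ga$ turns it into a thin strip, so we must bound the densities of projections of $\nu$. We prove a power saving, in the supremum norm, for each dyadic range of frequencies.

Suppose that some range has no saving. The cylinders that meet the relevant strip form a tree, and their phases must be aligned at most levels. Alignment at one level forces the slope of the renormalized strip into a very small set, which depends only on a terminal part of the word. So if we read the words \emph{backwards}, they are again confined to a line, and can be counted by the slicing bound for inverse words (Proposition \ref{key}). Comparing the forward and backward counts shows that many translates of one line nearly coincide. For algebraic groups this produces a large stabilizer.

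For Theorem \ref{generic} we use the same comparison differently. Since $\psi$ is not symmetric, a word and its inverse cannot both be typical for slices. This gives an open condition under which the saving holds.

The use of phase alignment goes back to Dolgopyat \cite{Do}; see also \cite{DJ}. Lemma \ref{flat} is a flattening estimate of the kind used by Khalil \cite{Kh}. The passage from near coincidences to stabilizers follows the pattern of the closing lemma of Lindenstrauss and Mohammadi \cite{LM}.

\subsection*{Organization}
\begin{itemize}
\item Sections \ref{sec:frames} and \ref{sec:lines} describe how $\Ga$ acts on shadows, lines and strips.
\item Section \ref{sec:flat} contains the flattening estimate.
\item Section \ref{sec:key} proves the main technical result, Proposition \ref{key}.
\item Section \ref{sec:dens} deduces that projections have bounded density.
\item Section \ref{sec:haus} proves Theorem \ref{main}.
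\item Section \ref{sec:open} proves Theorems \ref{generic} and \ref{slices}.
\end{itemize}

\section{Shadows, frames and codings}\label{sec:frames}

Passing to a subgroup of finite index does not change $\La$, $s$, $\nu$ or $\dl$. So by \cite{CT} we assume that $\Ga$ is free or an orientable closed surface group. A constant is \emph{absolute} if it depends only on $\Ga$.

We use the following standard facts \cite{GW}. The set $\La$ is identified with the Gromov boundary of $\Ga$. Each $y\in\La$ carries a line $T_y$, continuous and equivariant in $y$, with $T_y\cap\La=\{y\}$. Every non-trivial element has three real eigenvalues of distinct moduli. Finally, $\mu(g^{-1})=\oi\mu(g)$, where the involution $\oi$ exchanges $\alpha_1$ and $\alpha_2$.

Fix frames $\kappa_y\in\mathrm O(3)$ such that $\hat y=\kappa_ye_1$ represents $y$ and $\hat T_y=\kappa_y(e_1\wedge e_2)$ represents $T_y$. We identify a line with a covector $\ell$ vanishing on it, so the line $g^{-1}\ell$ is given by the covector $\ell g$. The \emph{coordinates of $\ell$ at $y$} are $(\ell_1,\ell_2,\ell_3)=\ell\kappa_y$. The measure $\nu$ has full support and no atoms, and it satisfies
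\begin{equation}\label{conf}
\nu(\ga E)=\int_E\|\ga\hat x\|^{-s-1}\,\|\ga\hat T_x\|^{2-s}\,d\nu(x).
\end{equation}

\subsection*{Shadows}
Let $O_R(\ga)$ be the set of $y\in\La$ such that a geodesic ray $[e,y)$ in $\Ga$ passes within $R$ of $\ga$. We always take $R$ large enough that $\nu(\ga^{-1}O_R(\ga))\asymp1$. In this section implied constants may depend on $R$.

\begin{lemma}\label{frame}
If $y\in O_R(\ga)$, then
$$\ga\,\kappa_{\ga^{-1}y}=\kappa_y\exp(\mu(\ga))\,b,$$
where $b$ is upper triangular and $\|b^{\pm1}\|\lesssim1$.
\end{lemma}

\begin{proof}
The matrix $t=\kappa_y^{-1}\ga\kappa_{\ga^{-1}y}$ is upper triangular. Its diagonal is given by the Busemann cocycle, so $|t_{ii}|\asymp e^{\la_i(\ga)}$ by \cite[Lemma 6.6 and Proposition 7.2]{DKO}. The entries of its first row are at most $e^{\la_1}$, and $|t_{11}t_{23}|\le\|\wedge^2\ga\|=e^{\la_1+\la_2}$.
\end{proof}

\begin{lemma}\label{basic}
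Let $y\in O_R(\ga)$.
\begin{enumerate}
\item If $\ga_1$ lies within $R$ of a geodesic $[e,\ga]$, then $\mu(\ga)=\mu(\ga_1)+\mu(\ga_1^{-1}\ga)+O(1)$.
\item $O_R(\ga)$ lies within $O(e^{-\alpha_1(\ga)})$ of $y$ and within $O(e^{-\rho(\ga)})$ of $T_y$. For $y'\in O_R(\ga)$, the line $T_{y'}$ is within $O(e^{-\alpha_2(\ga)})$ of $T_y$.
\item For each $C$ there is $R'$, depending only on $C$ and $R$, such that $\La\cap B(y,Ce^{-\rho(\ga)})\subset O_{R'}(\ga)$.
\item If $\ga E\subset O_R(\ga)$, then $\nu(\ga E)\asymp e^{-\psi(\ga)}\nu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1), (2) and (4) follow from Lemma \ref{frame} and \eqref{conf}. For (3), Lemma \ref{frame} shows that $\ga^{-1}B(y,ce^{-\rho(\ga)})$ has diameter $O(c)$ when $c$ is small. The Gromov products of its points in $\La$ with $\ga^{-1}$ are then bounded, which gives (3) for $C=c$. For larger $C$, replace $\ga$ by a point of $[e,y)$ a bounded distance earlier.
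\end{proof}

\begin{lemma}\label{stab}
If a non-elementary subgroup $H<\Ga$ preserves a line $\ell$, then $\ell$ contains the limit set of $H$.
\end{lemma}

\begin{proof}
A non-trivial $h\in H$ with fixed points $h^\pm\in\La$ preserves exactly three lines: $T_{h^+}$, $T_{h^-}$, and the line through $h^+$ and $h^-$. If $\ell=T_y$, then $H$ fixes $y$ and is elementary. So $h^\pm\in\ell$ for all such $h$.
\end{proof}

\subsection*{Coding}
We code $\La$ by reduced words if $\Ga$ is free, and by the Bowen--Series partition \cite{BS,Se} otherwise. This gives a finite directed graph with the following properties.

Each vertex $a$ carries a compact set $\La_a$ with non-empty interior in $\La$, and each edge $u$ carries an element $g_u\in\Ga$. The sets $\La_a$ cover $\La$, and $\La_a=\bigcup_{u:a\to b}g_u\La_b$. Distinct sets in either union have finite intersection. For a path $w$, let $g_w$ be the product of its labels, let $\La_w$ be the set at its terminal vertex, and call $[w]=g_w\La_w$ a \emph{cylinder}. Labels of paths are geodesic words, $[w]\subset O_{R_0}(g_w)$ for an absolute $R_0$, and $w\mapsto g_w$ has bounded fibers.

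Thus $\nu[w]\asymp e^{-\psi(g_w)}$. The measure also has short memory: if $w=w'v$, then for $E\subset\La_v$,
\begin{equation}\label{memory}
\frac{\nu(g_wE)}{\nu[w]}=\big(1+O(e^{-c|v|})\big)\frac{\nu(g_vE)}{\nu[v]} .
\end{equation}
Indeed, by Lemma \ref{frame} the logarithm of the integrand in \eqref{conf} for $g_{w'}$ is a uniformly Lipschitz function of the flag $(x,T_x)$ on $\La_{w'}$. These flags vary by $O(e^{-c|v|})$ on $[v]$.

\section{Lines and strips}\label{sec:lines}

\begin{definition}
A line, given by a unit covector $\ell$, is \emph{$C$-incident} to $\ga\in\Ga$ if its coordinates at some $y\in O_C(\ga)$ satisfy
$$|\ell_1|\le Ce^{-\alpha_1(\ga)}\qquad\text{and}\qquad|\ell_2|\ge1/C .$$
\end{definition}

So $\ell$ passes through the shadow of $\ga$, transversally to its long axis. We call an element \emph{long} if its length is large in terms of the constants at hand. Elements that are not long are finite in number and never affect our counts.

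\begin{lemma}\label{inc}
Let $\ell$ be $C$-incident to a long element $\ga$. There is $C'=C'(C)$ such that:
\begin{enumerate}
\item every line within $Ce^{-\alpha_1(\ga)}$ of $\ell$ is $C'$-incident to $\ga$;
\item $\ga^{-1}\ell$ is $C'$-incident to $\ga^{-1}$;
\item if $\ga_1$ is within $C$ of $[e,\ga]$ and $\ga_1^{-1}\ga$ is long, then $\ga_1^{-1}\ell$ is $C'$-incident to $\ga_1^{-1}\ga$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. For $\ga_1\in[e,\ga]$, Lemma \ref{frame} gives $\|\ell\ga_1\|\asymp\max_i|\ell_i|e^{\la_i(\ga_1)}$. So incidence implies
\begin{equation}\label{middle}
\|\ell\ga_1\|\asymp e^{\la_2(\ga_1)}\|\ell\|\qquad\text{for all }\ga_1\in[e,\ga].
\end{equation}
Conversely, \eqref{middle} at $\ga_1=\ga$ gives the bound on $\ell_1$. At the midpoint, the first and third terms of the maximum are then too small, so $|\ell_2|\gtrsim1$. Hence \eqref{middle} characterizes incidence, up to constants. By Lemma \ref{basic}(1) it passes to subsegments. It is also symmetric under reversal, because $\la_2(g^{-1})=-\la_2(g)$.
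\end{proof}

\subsection*{The slicing exponent}
Fix a lattice in the plane $\la_1+\la_2+\la_3=0$. The \emph{type} of $\ga$ is a lattice point nearest to $\mu(\ga)$, and the type of a path $w$ is that of $g_w$.

Let $\cD$ be the set of linear forms $\phi$ such that, for every $C$,
$$\sup_\ell\#\{\ga\text{ of type }\tau:\ \ell\text{ is $C$-incident to }\ga\}\le e^{\phi(\tau)+o(\|\tau\|)} .$$
This set is closed and contains $\delta_\rho(\Ga)\rho$. Define
$$\sigma=\min\{t\ge s-1:\ t\rho\in\cD\}>0 .$$

\begin{lemma}\label{cover}
For all $C,\eta>0$ there is $C'$ with the following property. Let $\ell$ be a unit covector and $0<r\le r'\le1$. Let $Y\subset\La$ have diameter at most $r'$, and suppose that $|\ell_1|\le Cr$ and $|\ell_2|\ge1/C$ at every point of $Y$. Then $Y$ is covered by $C'(r'/r)^{\sigma+\eta}$ balls of radius $r$.
\end{lemma}

\begin{proof}
For $y\in Y$ choose $\ga_y\in[e,y)$ with $e^{-\rho(\ga_y)}\asymp r$. Then $\ell$ is incident to $\ga_y$. By Lemma \ref{basic}(3), $Y$ lies in a shadow of bounded radius of a single element $\ga_1$ with $e^{-\rho(\ga_1)}\asymp r'$. The line $\ga_1^{-1}\ell$ is incident to each long $\ga_1^{-1}\ga_y$, and $\rho(\ga_1^{-1}\ga_y)=\log(r'/r)+O(1)$. So there are $O((r'/r)^{\sigma+\eta})$ distinct elements $\ga_y$.

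A point $y'\in Y$ with $\ga_{y'}=\ga_y$ is within $O(r)$ of both $\ell$ and $T_y$. These lines are transverse, so $y'$ is within $O(r)$ of $y$.
\end{proof}

\subsection*{Windows}
A \emph{pencil function} is a quotient $f=\ell/p$ of independent covectors, with $\|p\|=1$. Its level sets are the lines through a point. Its \emph{size} is $\|\ell\wedge p\|$. It is \emph{$C$-regular at $y\in\La$} if
$$|p(\hat y)|\ge1/C\qquad\text{and}\qquad|(\ell\wedge p)(\hat T_y)|\ge\|\ell\wedge p\|/C .$$
Adding a constant to $f$ changes neither its size nor its regularity.

\begin{lemma}\label{renorm}
For each $R$ there is $C_R$ with the following property. Suppose that $f$ is $C$-regular at a point of $O_R(\ga)$, and that $\ga$ is long in terms of $C$ and $R$. Then $f\circ\ga$ is $C_R$-regular on $\ga^{-1}O_R(\ga)$, and its size is $\asymp e^{-\alpha_1(\ga)}$ times that of $f$. Up to sign and an error $O(e^{-\alpha_1(\ga)})$, its denominator depends only on $\ga$. The implied constants depend on $C$ and $R$.
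\end{lemma}

\begin{proof}
By Lemma \ref{basic}(2), $f$ is $2C$-regular at every $y\in O_R(\ga)$. Lemma \ref{frame} gives $p\ga\kappa_{\ga^{-1}y}=(p_1e^{\la_1},p_2e^{\la_2},p_3e^{\la_3})b$, and the first entry dominates by a factor $\gtrsim e^{\alpha_1}$. The same argument applies to $\ell\wedge p$, whose image has norm $\asymp e^{\la_1+\la_2}\|\ell\wedge p\|$.
\end{proof}

A \emph{window} at a vertex $a$ is a pencil function of size one that is $C_{R_0}$-regular on $\La_a$. Let $f$ be a window and $w$ a long path starting at $a$. We record three consequences of the definitions.
\begin{itemize}
\item The function $f$ oscillates by $O(e^{-\alpha_1(g_w)})$ on $[w]$.
\item The function $f\circ g_w$ is a multiple of a window, by a factor $\asymp e^{-\alpha_1(g_w)}$.
\item If $[w]$ meets the strip $\{|f|\le e^{-\alpha_1(g_w)}\}$, then the line $\{f=0\}$ is $C$-incident to $g_w$, with $C$ absolute.
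\end{itemize}
In particular, for $\phi\in\cD$, and uniformly over all windows,
\begin{equation}\label{count}
\#\big\{w:\ \mu(g_w)=\tau+O(1),\ [w]\text{ meets }\{|f|\le e^{-\alpha_1(\tau)}\}\big\}\le e^{\phi(\tau)+o(\|\tau\|)} .
\end{equation}

\section{A flattening estimate}\label{sec:flat}

We use the following part of Shmerkin's inverse theorem. Norms of discrete measures are $\ell^2$-norms.

\begin{theorem}[{\cite[Theorem 2.1]{Sh}}]\label{inverse}
Given $\eta>0$ and $D_0$, there are $D\ge D_0$ and $\eta'>0$ such that the following holds for all large multiples $n$ of $D$. Let $\omega,\omega'$ be probability measures on $2^{-n}\mathbb Z\cap[0,1)$ with $\|\omega*\omega'\|_2\ge2^{-\eta'n}\|\omega'\|_2$. Then, after a translation of $\omega$, there are a set $A\subset\operatorname{supp}\omega$ with $\omega(A)\ge2^{-\eta n}$ and integers $R_j$, $0\le j<n/D$, such that:
\begin{enumerate}
\item each dyadic interval of length $2^{-jD}$ that meets $A$ contains exactly $R_j$ dyadic intervals of length $2^{-(j+1)D}$ that meet $A$;
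\item $D\cdot\#\{j:R_j>1\}\le\log_2\|\omega'\|_2^{-2}+\eta n$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{flat}
Fix $\sigma>0$, a constant $C$, and constants $C_\eta$ for $\eta>0$. For every $\e>0$ there is $q\ge2$ such that the following holds for all large $T$. Let $(z_u)$ be a finite family in $[-C,C]$ such that:
\begin{enumerate}
\item each interval of length $1/T$ contains at most $C$ of the $z_u$;
\item for $1/T\le r\le r'$ and every $\eta>0$, the $z_u$ in any interval of length $r'$ are covered by $C_\eta(r'/r)^{\sigma+\eta}$ intervals of length $r$.
\end{enumerate}
Then for all complex $c_u$ and every $1$-separated set $\Theta$ of diameter at most $T$,
$$\sum_{\theta\in\Theta}\Big|\sum_uc_ue^{i\theta z_u}\Big|^q\le T^\e\big(T^{\sigma/2}\|c\|_2\big)^q .$$
\end{lemma}

\begin{proof}
Let $F(\theta)=\sum c_ue^{i\theta z_u}$. Its derivative has the same form. So by the Sobolev inequality on unit intervals, and after modulating the coefficients, it suffices to bound $\int_{-T}^T|F|^q$. There are at most $T^{\sigma+o(1)}$ indices. Split the coefficients into $O(\log T)$ dyadic classes and a trivial remainder. We may then assume that $t\le|c_u|\le2t$ on a set $U$, and $c_u=0$ elsewhere. Thus $t|U|^{1/2}\le\|c\|_2$.

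Let $\eta$ be small in terms of $\e$ and $\sigma$. If $|U|\le T^{\sigma-\eta}$, then $|F|\le2T^{(\sigma-\eta)/2}\|c\|_2$, and any $q\ge4/\eta$ works. So suppose $|U|>T^{\sigma-\eta}$.

Apply Theorem \ref{inverse} with $D_0$ large in terms of $C_{\eta/2}$, and fix an integer $k>2/\eta+1/\eta'$. Choose a multiple $n$ of $D$ with $2^n\asymp T$. Let $\omega$ be the distribution of $z_u$ for uniform $u\in U$, rescaled into $[0,1/k)$ and rounded down to $2^{-n}\mathbb Z$.

Suppose that $\|\omega*\omega'\|_2\ge2^{-\eta'n}\|\omega'\|_2$. By (2) we have $R_j\le2^{D(\sigma+\eta)}$, and by (1) we have $\prod R_j=|A|\ge2^{(\sigma-3\eta)n}$. So $R_j>1$ for all but a proportion $4\eta/\sigma$ of the indices $j$. Hence $\|\omega'\|_2^2\le T^{-1+O(\eta)}$, with a constant depending only on $\sigma$.

Apply this with $\omega'=\omega,\omega^{*2},\dots,\omega^{*(k-1)}$. The norms are non-increasing and lie in $[2^{-n/2},1]$, so they cannot drop by $2^{-\eta'n}$ at every step. Therefore $\|\omega^{*k}\|_2^2\le T^{-1+O(\eta)}$.

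Put $q=2k$. Majorize the indicator of $[-T,T]$ by a dilate of a non-negative function with compactly supported Fourier transform, and expand $|F|^{2k}$. This gives
$$\int_{-T}^T|F|^q\lesssim_kT\,(t|U|)^q\,\|\omega^{*k}\|_2^2\le T^{O(\eta)}\big(T^{\sigma/2+o(1)}\|c\|_2\big)^q .\qedhere$$
\end{proof}

\section{Resonant strips}\label{sec:key}

Let $m$ be a large integer. A \emph{block} is a path of length $m$. Fix an absolute constant $B\ge10$ such that the type $\tau$ of every block satisfies
$$\alpha_1(\tau),\ \alpha_2(\tau)\ge m/B\qquad\text{and}\qquad\rho(\tau)\le Bm/2 .$$
For a sequence $\bt=(\tau_1,\dots,\tau_K)$ of such types, write $\tau=\sum_j\tau_j$, and write $\tau_{\le j}$, $\tau_{<j}$ and $\tau_{>j}$ for the partial sums. Given a starting vertex, let $\cW_j$ be the set of paths $u_1\cdots u_j$ in which each $u_k$ is a block of type $\tau_k$. Let $[\bt]$ be the union of the cylinders of $\cW_K$.

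We always fix $K$ before letting $m\to\infty$. The symbols $o(m)$, $\lesssim$ and $\asymp$ may depend on $K$, but the constants in $O(m)$ do not.

Fix a Schwartz function $\chi$ whose Fourier transform is $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\varphi(t)=\chi(t)-\frac12\chi(t/2)$, so that $\hat\varphi$ is supported in $\{1/2\le|\eta|\le2\}$.

\begin{definition}
Let $f$ be a window, and let $\xi>0$ satisfy $|\log\xi-\alpha_1(\tau)|\le Bm$. The triple $(f,\bt,\xi)$ is \emph{resonant} if
$$\Big|\int_{[\bt]}\varphi(\xi f)\,d\nu\Big|\ge e^{-Bm}\,e^{\sigma\rho(\tau)-\psi(\tau)} .$$
The group $\Ga$ is \emph{non-resonant} if there is $K_0$ such that, for each $K\ge K_0$, no triple with sufficiently large $m$ is resonant.
\end{definition}

The last factor is the largest mass that \eqref{count} allows for a strip of width $e^{-\alpha_1(\tau)}$.

\begin{prop}\label{key}
Let $\phi\in\cD$ and $\e>0$. There is $K_0$ such that for $K\ge K_0$ and $m$ large, every resonant triple has the following properties.
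\begin{enumerate}
\item $\sigma\rho(\tau)\le\min\{\phi(\tau),\phi(\oi\tau)\}+\e Km$.
\item Let $\e K\le k\le K/2$ and $\ell=\{f=0\}$. There is a set $\cP\subset\cW_k$ with $|\cP|\ge e^{\sigma\rho(\tau_{\le k})-\e Km}$ such that $\ell$ is $C$-incident to $g_w$ for all $w\in\cP$, with $C$ absolute, and the lines $g_w^{-1}\ell$, $w\in\cP$, are within $e^{-Km/4B}$ of each other.
\end{enumerate}
\end{prop}

The rest of this section is the proof. We obtain errors that are absolute multiples of $\e Km$, which is enough. Constants in $O(m)$ may depend on $\phi$.

\subsection*{Normalized measures}
Put $\xi_j=\xi e^{-\alpha_1(\tau_{\le j})}$ and $N_j=e^{\sigma\rho(\tau_{j+1})}$. For $w\in\cW_j$, define a measure on $\La_w$ by
$$\nu_w(E)=e^{\psi(\tau_{>j})-\sigma\rho(\tau_{>j})}\,\frac{\nu(g_wE\cap[\bt])}{\nu[w]} .$$
Then
\begin{equation}\label{rec}
\nu_w=N_j^{-1}\sum_{u:\,wu\in\cW_{j+1}}c_{wu}\,(g_u)_*\nu_{wu},\qquad c_{wu}\asymp1 .
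\end{equation}
The function $\xi f\circ g_w$ is a multiple of a window by a factor $\asymp\xi_j$. Each cylinder of the last level has $\nu_w$-mass $\asymp e^{-\sigma\rho(\tau_{>j})}$. So \eqref{count} gives
\begin{equation}\label{trivial}
\nu_w\{|\xi f\circ g_w-t|\le1\}\le e^{Bm+o(m)}\qquad\text{for all }t\in\R .
\end{equation}

For the empty path $\emptyset$, resonance gives $|\int\varphi(\xi f)\,d\nu_\emptyset|\ge e^{-Bm}$. By \eqref{trivial}, multiplying $\varphi(t)$ by $\exp(-t^2e^{-4Bm})$ changes this integral by at most $e^{-3Bm+o(m)}$. Now expand $\varphi$ as a Fourier integral. We find $\eta$ with $1/2\le|\eta|\le2$ such that $\Phi=\eta\xi f$ and $W=|\eta|e^{2Bm}$ satisfy
\begin{equation}\label{root}
\Big|\int e^{i\Phi-(\Phi/W)^2}d\nu_\emptyset\Big|\gtrsim e^{-Bm}.
\end{equation}

\subsection*{Majorants}
Let $K_1$ be the largest $j$ with $\xi_j\ge e^{30Bm}$. Then $K-K_1$ is bounded by an absolute constant, and $\xi_{K_1}\le e^{31Bm}$.

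For $w\in\cW_j$, let $\Phi_w=\Phi\circ g_w$, with denominator $p_w$, and put
$$\Sigma_w=\{x\in\La_w:|\Phi_w(x)|\le mW\}.$$
Let $\cT_j$ be the set of $w\in\cW_j$ with $\Sigma_w\ne\emptyset$. The sets $\cT_0,\dots,\cT_{K_1}$ form a tree, and we call the elements of $\cT_{K_1}$ \emph{leaves}. By \eqref{count}, a node of $\cT_j$ has at most $N_je^{o(m)}$ children.

For a complex covector $M$ and $\Delta\in\mathbb C$, put
$$J_w(M,\Delta)=\int G\big(\Phi_w+M/p_w,\Delta\big)\,d\nu_w,\qquad G(t,\Delta)=e^{it-(\Delta+t/W)^2}.$$
This is an entire function on $\mathbb C^4$.

Call an error \emph{negligible} if it is $O(e^{-10Bm})$. Outside $\Sigma_w$ the integrand is at most $e^{-m^2/2}$, even for $\|(M,\Delta)\|\le\sqrt m$, so that region contributes negligibly. By \eqref{trivial}, $\nu_w(\Sigma_w)\le e^{3Bm+o(m)}$. Hence
\begin{equation}\label{big}
|J_w(M,\Delta)|\le e^{4Bm}\qquad\text{for }\|(M,\Delta)\|\le\sqrt m .
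\end{equation}
For the same reason, when $(M,\Delta)$ is bounded, changing the phase by $O(e^{-15Bm})$ on $\Sigma_w$ causes a negligible error. So does multiplying $\nu_w$ by a density $1+O(e^{-15Bm})$. Both statements remain true if a real function bounded by $W$ is first added to the phase.

Define
$$H_w=\max\Big\{e^{-3Bm},\sup_{\|(M,\Delta)\|\le1}|J_w|\Big\},\qquad Q_w=\Big(N_j^{-1}\sum_{u:\,wu\in\cT_{j+1}}H_{wu}^2\Big)^{1/2}.$$
Apply the three circles theorem on complex lines through the origin, with radii $1<r<\sqrt m$. By \eqref{big}, for each fixed $r$,
\begin{equation}\label{double}
\sup_{\|(M,\Delta)\|\le r}|J_w|\le H_w\,e^{7Bm\log r/\log\sqrt m}=e^{o(m)}H_w .
\end{equation}
We have $(M/p_w)\circ g_u=M_u/p_{wu}$, where $M_u$ is linear in $M$ and $\|M_u\|\lesssim\|M\|$. So \eqref{rec}, \eqref{double} and the Cauchy--Schwarz inequality give
\begin{equation}\label{HQ}
H_w\le e^{o(m)}Q_w\qquad\text{whenever }H_w\ge e^{-2Bm}.
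\end{equation}

\subsection*{Many leaves have few damped ancestors}
Let $q$ be given by Lemma \ref{flat} for $\e$ and for constants, depending only on $\Ga$, that arise in Lemma \ref{slope} below. Put $\delta=\e/q$. A node $w$ is
\begin{itemize}
\item \emph{small} if $H_w<e^{-2Bm}$;
\item \emph{sharp} if it is not small and $H_w\ge e^{-\delta m}Q_w$;
\item \emph{damped} otherwise.
\end{itemize}
Let $\cS$ be the set of leaves with no small ancestor and at most $6B/\delta$ damped ancestors.

Starting from the root, iterate the square of \eqref{HQ}. Gain a factor $e^{-2\delta m}$ at each damped node, and stop at small nodes. The small nodes contribute at most $e^{-4Bm+o(m)}$ to $H_\emptyset^2$. By \eqref{big}, so do the leaves with more than $6B/\delta$ damped ancestors. On the other hand, $H_\emptyset^2\gtrsim e^{-2Bm}$ by \eqref{root}. Each leaf of $\cS$ contributes at most $e^{-\sigma\rho(\tau_{\le K_1})+8Bm+o(m)}$. Therefore
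\begin{equation}\label{many}
|\cS|\ge e^{\sigma\rho(\tau)-O(m)} .
\end{equation}
Also $|\cS|\le e^{\phi(\tau)+O(m)}$ by \eqref{count}. This proves the first inequality of Proposition \ref{key}(1).

\subsection*{Slopes}
Fix a point in each $\La_a$. For a leaf $\omega=u_1\cdots u_{K_1}$, let $x^{K_1}$ be the chosen point of $\La_\omega$. Put
$$\omega|j=u_1\cdots u_j,\qquad x^j=g_{u_{j+1}\cdots u_{K_1}}x^{K_1},\qquad P=\Phi(x^0).$$
Then $|P|\lesssim\xi_{K_1}$. In the coordinates $(v_1,v_2,v_3)$ of the frame $\kappa_{x^j}$ we can write
\begin{equation}\label{normal}
\Phi_{\omega|j}=P+S_j\,\frac{v_2+\vartheta_jv_3}{\tilde p_j},\qquad \tilde p_j=\frac{p_{\omega|j}}{p_{\omega|j}(\hat x^j)} .
\end{equation}
By regularity, $|S_j|\asymp\xi_j$, and $|\vartheta_j|$ is bounded by an absolute constant. The number $\vartheta_j$ is the slope of the level line $\ell^j$ of $\Phi_{\omega|j}$ through $x^j$.

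The number $S_j$ is the derivative of $\Phi_{\omega|j}$ along $T_{x^j}$ at $x^j$. So $S_j/S_{K_1}$ depends only on the blocks after $u_j$. By Lemma \ref{frame}, the covector $(0,1,\vartheta_j)$ is carried to
$$(0,\ e^{\la_2}b_{22},\ e^{\la_2}b_{23}+\vartheta_je^{\la_3}b_{33}).$$
So $\vartheta_{j+1}$ is an affine function of $\vartheta_j$, with coefficient $\asymp e^{-\alpha_2(\tau_{j+1})}$. This function also depends only on the blocks after $u_j$.

Put $\beta=e^{-50Bm}$. Choose an absolute integer $j_0$ such that the errors in \eqref{memory} and Lemma \ref{renorm} are $O(\beta)$ for paths made of $j_0$ blocks.

\begin{lemma}\label{slope}
Let $j_0<j<K_1$ and $T=e^{\rho(\tau_{j+1})}$. Let $\mathcal C$ be a set of leaves that share the blocks $u_k$, $k>j-j_0$. Suppose that on $\mathcal C$ the numbers $P$ and $S_{K_1}$ vary by at most $\beta$, and $\vartheta_{j+1}$ varies by at most $1/\xi_{j+1}$. Then $\vartheta_j$ varies by $O(T/\xi_j)$ on $\mathcal C$. If moreover $\omega|j$ is sharp for every $\omega\in\mathcal C$, then the values of $\vartheta_j$ are covered by $e^{\e Bm}$ intervals of length $1/\xi_j$.
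\end{lemma}

\begin{proof}
The first assertion follows from the affine relation, since $e^{\alpha_2(\tau_{j+1})}/\xi_{j+1}=T/\xi_j$. For the second, choose $\omega\in\mathcal C$ for which $Q_w$ is least, where $w=\omega|j$. Let $\omega'\in\mathcal C$, and use primes for its data. Put
$$\zeta=v_3/\tilde p_j,\qquad\theta=S_j(\vartheta_j'-\vartheta_j),\qquad\text{so that }|\theta|\lesssim T\le e^{Bm/2}.$$

\emph{Step 1: comparing $w'$ with $w$.}
The paths $w$ and $w'$ share their last $j_0$ blocks. So $\nu_{w'}=(1+O(\beta))\nu_w$ and, choosing signs, $p_{w'}=p_w+O(\beta)$. Also $S_j'/S_j=1+O(\beta)$. Formula \eqref{normal} gives
$$\Phi_{w'}-P'=(1+O(\beta))\,(\Phi_w-P+\theta\zeta)\qquad\text{on }\La_w .$$
Hence $\Phi_{w'}=\Phi_w+\theta\zeta+O(e^{-15Bm})$ on $\Sigma_w$, and $|\Phi_{w'}|\ge0.9\,mW$ on the rest of $\La_w$. So for $\|(M,\Delta)\|\le1$, up to a negligible error,
\begin{equation}\label{compare}
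J_{w'}(M,\Delta)=\int G\big(\Phi_w+M/p_w+\theta\zeta,\Delta\big)\,d\nu_w .
\end{equation}

\emph{Step 2: expanding over the children of $w$.}
For each child $wu$ choose $y_u\in[u]\cap\Sigma_w$, and put $z_u=\zeta(y_u)$. Let $\ell_u$ be a unit covector vanishing on $T_{y_u}$. By regularity,
$$\zeta=z_u+O(1/\xi_j)\cdot\big(\Phi_w-\Phi_w(y_u)\big)+O(1)\cdot\ell_u/p_w,$$
where the two coefficients are real constants. On $\Sigma_w$, the middle term times $\theta$ is $O(e^{-15Bm})$. By Lemma \ref{frame}, the last term composed with $g_u$ has the form $T^{-1}M_u'/p_{wu}$ with $\|M_u'\|\lesssim1$. So by \eqref{rec}, up to a negligible error, the right side of \eqref{compare} equals
$$N_j^{-1}\sum_ue^{i\theta z_u}F_u(M,\Delta,\theta/T),$$
where
$$F_u(M,\Delta,t)=c_{wu}\,J_{wu}\big(M_u+tM_u',\ \Delta+tTz_u/W\big).$$
The entire functions $F_u$ do not depend on $\omega'$. By \eqref{double}, $|F_u|\le e^{o(m)}H_{wu}$ on each fixed ball.

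Let $E(\theta)$ be the supremum of the modulus of this sum over $\|(M,\Delta)\|\le1$. Since $w'$ is sharp, and by the choice of $w$,
\begin{equation}\label{large}
E(\theta)\ge\tfrac12H_{w'}\ge\tfrac12e^{-\delta m}Q_{w'}\ge\tfrac12e^{-\delta m}Q_w>0 .
\end{equation}

\emph{Step 3: flattening.}
The points $y_u$ lie within $1/T$ of the line $\{\Phi_w=0\}$, and this line is uniformly transverse to the lines $T_{y_u}$. By \eqref{normal}, the distance between $y_u$ and $y_{u'}$ is comparable to $|z_u-z_{u'}|$, up to an error $O(1/T)$. So Lemma \ref{cover} gives hypothesis (2) of Lemma \ref{flat}. Lemma \ref{basic}(3) gives hypothesis (1), because $\rho(g_u)=\log T+O(1)$. The constants here depend only on $\Ga$.

Expand $F_u$ in a Taylor series on a fixed polydisc, twice as large as the range of $(M,\Delta,\theta/T)$. Apply Lemma \ref{flat} to each coefficient, and sum using Cauchy's estimates and Minkowski's inequality. Since $N_j=T^\sigma$, we get
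$$\sum_{\theta\in\Theta}E(\theta)^q\le e^{o(m)}\,T^\e\,Q_w^q$$
for every $1$-separated set $\Theta$ of values of $\theta$. By \eqref{large}, $|\Theta|\le T^\e e^{q\delta m+o(m)}$. As $q\delta=\e$, $T\le e^{Bm/2}$ and $|S_j|\asymp\xi_j$, this proves the lemma.
\end{proof}

\subsection*{Counting backwards}
Choose an absolute integer $j_1\ge1$ such that $\xi_j\ge e^{(j_0+2)Bm}$ for all $j\le K_1-j_1$. We describe a leaf of $\cS$ in stages.

First record the set of its damped levels, the numbers $P$ and $S_{K_1}$ to precision $\beta$, and its last $j_0+j_1$ blocks. Record also $\vartheta_j$ to precision $1/\xi_j$ for $j=K_1-j_1+1$. There are $e^{O(m)}$ possibilities for all this.

Then, for $j=K_1-j_1,\dots,j_0+1$ in turn, record two more items.
\begin{enumerate}
\item[(a)] \emph{The slope $\vartheta_j$, to precision $1/\xi_j$.} By Lemma \ref{slope}, there are at most $e^{\e Bm}$ possibilities if the level is sharp, and at most $e^{Bm}$ if it is damped.
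\item[(b)] \emph{The block $u_k$, where $k=j-j_0$.} The point $x^k$ is already known. The affine relations determine $\vartheta_k$, hence the line $\ell^k$, to within $e^{-Bm}$. The line $\ell^{k-1}=g_{u_k}\ell^k$ passes through $x^{k-1}\in[u_k]$ and is uniformly transverse to $T_{x^{k-1}}$. So it is incident to $g_{u_k}$. By Lemma \ref{inc}(1),(2), any fixed approximation of $\ell^k$ to within $e^{-Bm}$ is incident to $g_{u_k}^{-1}$. So there are at most $e^{\phi(\oi\tau_k)+o(m)}$ possibilities.
\end{enumerate}
After stage $j$, the number of possible records is therefore at most
\begin{equation}\label{records}
\exp\big(\phi(\oi\tau_{>j})+\e BKm+O(m/\delta)\big).
\end{equation}
Since $\delta$ does not depend on $K$, the last term is at most $\e Km$ once $K$ is large.

After the final stage the leaf is determined. Comparing \eqref{records} with \eqref{many} proves the second inequality in Proposition \ref{key}(1).

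For part (2), use \eqref{records} with $\phi=\sigma\rho$ and $j=k$. Some record is shared by at least $e^{\sigma\rho(\tau_{\le k})-(B+2)\e Km}$ leaves. They have the same blocks after $u_k$, so their prefixes $w=\omega|k$ are distinct. These prefixes lie in $\cT_k$, so they are incident to $\ell$. By \eqref{normal}, the line $g_w^{-1}\ell$ is given by the covector $v_2+\vartheta_kv_3+(P/S_k)\tilde p_k$. So these lines agree to within $e^{O(m)}/\xi_k\le e^{-Km/4B}$. This completes the proof of Proposition \ref{key}. \qed

\section{Non-resonance and bounded densities}\label{sec:dens}

We give two criteria for non-resonance. The first is the condition
\begin{equation}\tag{S}\label{S}
\text{there are $\phi\in\cD$ and $c>0$ with }\ \phi+\phi\circ\oi=2(s-1-c)\rho .
\end{equation}

\begin{prop}\label{SN}
If \eqref{S} holds, then $\Ga$ is non-resonant.
\end{prop}

\begin{proof}
For a resonant triple, Proposition \ref{key}(1) gives $\sigma\rho(\tau)\le(s-1-c)\rho(\tau)+\e Km$. Since $\sigma\ge s-1$ and $\rho(\tau)\ge Km/B$, this fails when $\e<c/B$.
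\end{proof}

\begin{prop}[Closing]\label{closing}
If $\Ga$ has algebraic entries and $\dl<\sigma$, then $\Ga$ is non-resonant.
\end{prop}

\begin{proof}
Suppose not. Let $\eta>0$ be small and $L$ large. Apply Proposition \ref{key}(2) with $k/K$ small in terms of $L$, and with $\e$ much smaller. We obtain arbitrarily large $R$, a line $\ell$, and a set $\cP\subset\Ga$ of elements of equal length $n\asymp R$ such that:
\begin{itemize}
\item $|\cP|\ge e^{(\sigma-\eta)R}$;
\item each $\ga\in\cP$ is incident to $\ell$ and has $\rho(\ga)=R+o(R)$;
\item the lines $\ga^{-1}\ell$, $\ga\in\cP$, are within $e^{-LR}$ of each other.
\end{itemize}
In this proof the implied constants are absolute.

\emph{A common invariant line.}
Each $h=\ga'\ga^{-1}$ with $\ga,\ga'\in\cP$ moves $\ell$ by at most $e^{-(L-O(1))R}$. Its entries lie in a fixed number field and have logarithmic height $O(R)$.

Fix one such $h_0\ne e$. Its eigenvalues are real and distinct. They and its spectral projections are algebraic, of bounded degree and logarithmic height $O(R)$. By Liouville's inequality, the gaps between the eigenvalues are at least $e^{-O(R)}$, and the projections have norm at most $e^{O(R)}$. So $\ell$ is within $e^{-(L-O(1))R}$ of an $h_0$-invariant line $\ell_0$, which is algebraic of bounded degree and logarithmic height $O(R)$.

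For each $h$ as above, the coordinates of $\ell_0h\wedge\ell_0$ are algebraic numbers of the same kind, and their size is at most $e^{-(L-O(1))R}$. If $L$ is large, they vanish. So $H=\operatorname{Stab}_\Ga\ell_0$ contains $\cP\cP^{-1}$.

\emph{The growth of $H$.}
Let $t=A\eta R$, with $A$ a large absolute constant, and fix $\ga\in\cP$. Suppose that $\ga'\in\cP$ has Gromov product $(\ga,\ga')_e\ge t$. Then $\ga'=\ga_1\ga_2$, where $|\ga_1|=\lfloor t\rfloor$ and $\ga_1$ takes boundedly many values. The element $\ga_2$ is incident to $\ga_1^{-1}\ell$, and $\rho(\ga_2)\le R-ct+o(R)$. So there are at most $e^{\sigma(R-ct)+o(R)}\le|\cP|/2$ such $\ga'$. By Lemma \ref{inc}(1),(2), all elements of $\cP^{-1}$ are incident to a single line, so the same bound holds for the inverses.

Hence there are at least $(|\cP|/2)^{2k}$ words $\ga_1\ga_2^{-1}\ga_3\cdots\ga_{2k}^{-1}$, with $\ga_j\in\cP$, in which consecutive factors cancel by less than $t$. For small $\eta$ we have $n>4t$. By hyperbolicity, the partial products then lie within $t+O(1)$ of a geodesic from $e$ to the full product. So each element of $H$ arises from at most $(ne^{O(t)})^{2k}$ of these words.

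Since $\rho(g)=\log(\|g\|\|g^{-1}\|)$ is subadditive, each product has $\rho\le2k(R+o(R))$. Letting $k\to\infty$ gives $\delta_\rho(H)\ge\sigma-O(\eta)$. For small $\eta$ this contradicts $\dl<\sigma$.
\end{proof}

\subsection*{Consequences of non-resonance}
For a finite measure $\omega$ on $\R$, put
$$D_\xi=\xi\sup_y\omega[y,y+1/\xi],\qquad\Delta_\xi=\xi\sup_y\Big|\int\varphi(\xi(t-y))\,d\omega(t)\Big| .$$
For $\xi_0\le\xi_1$ we have
\begin{equation}\label{LP}
D_{\xi_1}\lesssim D_{\xi_0}+\sum_{k\ge1:\ 2^k\xi_0\le2\xi_1}\Delta_{2^k\xi_0}.
\end{equation}
Indeed, by telescoping, the right side bounds the convolution of $\omega$ with $\xi\chi(\xi\,\cdot)$ for some $\xi\ge\xi_1$. Now convolve with a non-negative bump of width $1/\xi_1$ whose Fourier transform is supported in $[-\xi_1,\xi_1]$.

\begin{prop}\label{bounded}
Suppose that $\Ga$ is non-resonant. Then:
\begin{enumerate}
\item $\sigma=s-1$;
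\item condition \eqref{S} holds;
\item for each $C$ there is $C'$ such that, if a pencil function $f$ of size one is $C$-regular on a Borel set $E\subset\La$, then $f_*(\nu|_E)$ has density at most $C'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi'$ be either $\psi$ or $\delta_\rho(\Ga)\rho$. In both cases $\Ga$ has at most $e^{\psi'(\tau)+o(\|\tau\|)}$ elements of type $\tau$. Put $\mathsf E=\sigma\rho+\alpha_1-\psi'$.

\emph{Claim.} For each $\eta\in(0,1)$ there is $\e>0$ with the following property. For every $C$, a line is $C$-incident to at most $e^{(\sigma-\e)\rho(\tau)}$ elements of type $\tau$, whenever $\tau$ is large and $\mathsf E(\tau)\ge\eta\rho(\tau)$.

For a type sequence $\bt$, let $Z(\bt)$ be the largest number of paths of $\cW_K$ that meet a strip $\{|f|\le e^{-\alpha_1(\tau)}\}$, where $f$ is a window. Let $K\ge K_0$. Apply \eqref{LP} to $\omega=f_*(\nu|_{[\bt]})$, with $\xi_0=e^{\alpha_1(\tau_{<K})}$ and $\xi_1=e^{\alpha_1(\tau)}$.

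To bound $D_{\xi_0}$, use \eqref{count} for the first $K-1$ blocks, and count all possible last blocks. This gives
$$D_{\xi_0}\le\xi_0\,e^{\sigma\rho(\tau_{<K})+\psi'(\tau_K)-\psi(\tau)+o(m)}=\xi_1\,e^{\sigma\rho(\tau)-\psi(\tau)-\mathsf E(\tau_K)+o(m)} .$$
Non-resonance, applied to the windows $f-y$, bounds each remaining term of \eqref{LP} by $2\xi_1e^{\sigma\rho(\tau)-\psi(\tau)-Bm}$. Each cylinder has mass $\asymp e^{-\psi(\tau)}$, so
\begin{equation}\label{saving}
Z(\bt)\le\exp\big(\sigma\rho(\tau)-\min\{Bm,\mathsf E(\tau_K)\}+o(m)\big).
\end{equation}

Now fix $K'$ large in terms of $K_0$ and $\eta$. Let $\ga$ of type $\tau$ be $C$-incident to $\ell$, at the point $y$. Coding $y$ gives a path $w$ with $y\in[w]$ and $g_w$ a bounded distance from $\ga$. Write $w=w_0u_1\cdots u_{K'}w_1$, where $|w_0|$ is large in terms of $C$, the $u_j$ are blocks of equal length $m$, and $|w_1|<K'$.

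Choose a unit covector $p$, depending only on $w_0$, with $|p|\ge1/2$ on $[w_0]$. By Lemma \ref{renorm}, $(\ell/p)\circ g_{w_0}$ is a multiple of a window $f$. The cylinder $[u_1\cdots u_{K'}]$ meets the strip $\{|f|\lesssim e^{-\alpha_1(\tau)}\}$. There are only polynomially many choices of $m$, $w_0$, $w_1$ and the types $\tau_j$ of the blocks, so we may fix them.

Since $\mathsf E(\tau)\ge\eta\rho(\tau)$ and $K'$ is large, some $K\in[K_0,K']$ has $\mathsf E(\tau_K)\ge\eta m/2B$. Use \eqref{saving} for the first $K$ blocks and \eqref{count} for the others. The number of paths is at most $e^{\sigma\rho(\tau)-\eta m/2B+o(m)}$. As $\rho(\tau)\le BK'm$, the claim follows.

(1) Take $\psi'=\psi$, so that $\mathsf E=(\sigma-s+1)\rho$. If $\sigma>s-1$, the claim gives $(\sigma-\e)\rho\in\cD$ for some $\e>0$. This contradicts the minimality of $\sigma$.

(2) The symmetrization of $\psi$ is $(s-\frac12)\rho$. Since $\psi$ is not symmetric and $\Ga$ is Zariski dense, \cite[Proposition 9.10]{DKO} gives $\delta_\rho(\Ga)<s-\frac12$. Take $\psi'=\delta_\rho(\Ga)\rho$. Then $\mathsf E+\mathsf E\circ\oi=4\eta\rho$, where $2\eta=s-\frac12-\delta_\rho(\Ga)>0$.

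Put $\phi=\sigma\rho-t(\mathsf E-\eta\rho)$, with $t>0$ small. Where $\mathsf E\le\eta\rho$ we have $\phi\ge\sigma\rho$. Elsewhere in the positive chamber $\phi\ge(\sigma-\e)\rho$, with $\e$ given by the claim. So $\phi\in\cD$, and $\phi+\phi\circ\oi=2(s-1-t\eta)\rho$.

(3) Cut $E$ into cylinders of a fixed large length. By Lemmas \ref{renorm} and \ref{basic}(4), it suffices to treat $\omega=f_*(\nu|_{\La_a})$ for a window $f$.

Given a large $\xi$, put $m=\lfloor(\log\xi)/BK_0\rfloor$. Cut each infinite path after the first block at which $\alpha_1(\tau_{\le K})\ge\log\xi$. This divides $\La_a$, up to a null set, into polynomially many sets $[\bt]$, each with $K_0\le K\le2B^2K_0$. By (1), $\sigma\rho-\psi=-\alpha_1$. So non-resonance gives
$$\Delta_\xi\le\xi\sum_\bt e^{-Bm-\alpha_1(\tau)}\le e^{-Bm+o(m)}\le\xi^{-c},$$
with $c>0$ independent of $f$ and $\xi$. By \eqref{LP} with $\xi_0=1$, the numbers $D_\xi$ are uniformly bounded.
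\end{proof}

\section{Hausdorff measures}\label{sec:haus}

\begin{prop}\label{finite}
We always have $\cH^s|_\La\lesssim\nu$.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(2), a cylinder $[w]$ is covered by $O(e^{\alpha_2(g_w)})$ balls of radius $e^{-\rho(g_w)}$. The sum of the $s$-th powers of the radii is $O(e^{-\psi(g_w)})=O(\nu[w])$, because $\psi=s\rho-\alpha_2$. Every open subset of $\La$ is a union of arbitrarily small cylinders with null overlaps. Outer regularity finishes the proof.
\end{proof}

\begin{prop}\label{frost}
If $\Ga$ is non-resonant, then \eqref{sull} holds.
\end{prop}

\begin{proof}
Let $y\in\La$, let $r$ be small, and put $E=\La\cap B(y,r)$. Choose $\ga\in[e,y)$ with $e^{-\rho(\ga)}\asymp r$. By Lemma \ref{basic}(3), $E\subset O_R(\ga)$ for an absolute $R$.

Let $f=v_2/v_1$, in the coordinates of the frame $\kappa_y$. It is $1$-regular at $y$, and $|f|\lesssim r$ on $E$. By Lemma \ref{renorm}, $f\circ\ga$ is uniformly regular on $\ga^{-1}E$ and has size $\asymp e^{-\alpha_1(\ga)}$. So Proposition \ref{bounded}(3) gives $\nu(\ga^{-1}E)\lesssim re^{\alpha_1(\ga)}$. Therefore
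$$\nu(E)\lesssim re^{\alpha_1(\ga)-\psi(\ga)}=re^{-(s-1)\rho(\ga)}\asymp r^s .$$
The mass distribution principle gives $\nu\lesssim\cH^s|_\La$, and Proposition \ref{finite} gives the reverse inequality.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Since $\sigma\ge s-1$, part (1) follows from Propositions \ref{closing} and \ref{frost}. For part (2), we assume $\cH^s(\La)>0$ and show that $\dl\le s-1$.

The upper $s$-density of $\nu$ is finite $\cH^s$-almost everywhere \cite[Theorem 6.9]{Ma}. By Proposition \ref{finite}, there is therefore a Borel set $E$ with $\nu(E)>0$ such that
$$\nu(E\cap U)\lesssim(\operatorname{diam}U)^s\qquad\text{for all Borel sets }U.$$
By martingale convergence and Lemma \ref{basic}(4), there are paths $w_n$, ending at one vertex $b$, such that $\nu(\La_b-g_{w_n}^{-1}E)\to0$. We may assume that $g_{w_n}^{-1}$ converges to a point $z\in\La$.

Fix $V\in\La$ and a compact set $F\subset\La-\{V\}$. Choose $h_k\in\Ga$ converging to an interior point of $\La_b$ other than $z$, with $h_k^{-1}\to V$. Then $h_kF\subset\La_b$ for large $k$, and $h_k^{-1}z\to V$. Put $\ga_k=g_{w_n}h_k$, with $n$ large in terms of $k$. We get
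$$\ga_k^{-1}\to V,\qquad\nu(F-\ga_k^{-1}E)\to0,\qquad \ga_kF\subset O_R(\ga_k),$$
with $R$ depending only on $F$ and $V$.

Write $\ga_k=\kappa\exp(\mu(\ga_k))\kappa'$ with $\kappa,\kappa'\in\mathrm O(3)$. Define $f_k(x)=v_2/v_1$, where $v=\kappa'\hat x$. Along a subsequence, $f_k$ converges uniformly on $F$ to a pencil function $f$. Its level lines pass through $V$, and its denominator vanishes on $T_V$.

If $I$ is an interval of length $e^{-\alpha_2(\ga_k)}$, then $\ga_k(F\cap f_k^{-1}I)$ has diameter $O(e^{-\rho(\ga_k)})$. By Lemma \ref{basic}(4),
$$\nu(F\cap\ga_k^{-1}E\cap f_k^{-1}I)\lesssim e^{\psi(\ga_k)-s\rho(\ga_k)}=|I| .$$
Summing over such intervals and letting $k\to\infty$, we see that $f_*(\nu|_F)$ has bounded density.

Now let $H$ be a non-elementary subgroup preserving a line $\ell$. By Lemma \ref{stab}, $\ell$ contains two distinct limit points $x_1,x_2$ of $H$. For $R$ large, each shadow $O_R(h)$, $h\in H$, contains $hx_1$ or $hx_2$, and so meets $\ell$. If $h$ is long, this shadow also avoids a fixed neighborhood of $x_1$ or of $x_2$.

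The shadows of elements of type $\tau$ have diameter $O(e^{-\alpha_1(\tau)})$, mass $\asymp e^{-\psi(\tau)}$ and bounded overlap. Apply the density bound with $V=x_1$ and with $V=x_2$. It shows that $H$ has $O(e^{\psi(\tau)-\alpha_1(\tau)})=O(e^{(s-1)\rho(\tau)})$ elements of type $\tau$. Hence $\delta_\rho(H)\le s-1$. \qed

\section{An open and dense set of representations}\label{sec:open}

Let $\Sigma$ be as in Theorem \ref{generic}, and let $\mathcal A$ be the set of Zariski dense Anosov representations with $s>1$. This set is open, and $s$ is continuous on it \cite{GW,LPX}. The boundary maps vary continuously, and the constants in Lemma \ref{frame} are locally uniform \cite{GW}. We use the same coding for all representations.

\begin{lemma}\label{open}
Condition \eqref{S} is open in $\mathcal A$.
\end{lemma}

\begin{proof}
Let $\phi\in\cD$ for a representation $\pi_0$, and put $\phi'=\phi+\e\rho$ with $\e>0$. It suffices to show that $\phi'\in\cD$ for all $\pi$ near $\pi_0$.

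Let $C$ be the incidence constant for windows from Section \ref{sec:lines}, chosen uniformly near $\pi_0$. There is $c>0$ such that for large $m$ and every line,
$$\sum_ue^{-\phi'(g_u)}\le e^{-cm},$$
where the sum is over the blocks that are $2C$-incident to the line for $\pi_0$. Fix such an $m$, large. There are finitely many blocks. So for $\pi$ near $\pi_0$, the corresponding sum over $C$-incident blocks is at most $2e^{-cm}$.

Suppose that $\ell$ is $C'$-incident to $g_w$ for $\pi$, at a point of $[w]$. Write $w=w_0u_1\cdots u_Kw_1$, where $|w_0|=n$, $n\le|w_1|<n+m$, and $n$ is large in terms of $C'$. Choose $p$ as in the proof of Proposition \ref{bounded}, and put $w'=w_0u_1\cdots u_{j-1}$. By Lemma \ref{renorm}, $(\ell/p)\circ g_{w'}$ is a multiple of a window $f$. Since $w_1$ is long, $[u_j]$ meets $\{|f|\le e^{-\alpha_1(g_{u_j})}\}$. So $u_j$ is $C$-incident to $g_{w'}^{-1}\ell$.

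Sum $e^{-\phi'(g_w)}$ over all such $w$, one block at a time. By Lemma \ref{basic}(1), each block contributes a factor $O(e^{-cm})$, which is less than $1/2$ for our choice of $m$. So the total is bounded uniformly in $\ell$. Hence $\phi'\in\cD$ for $\pi$.
\end{proof}

\begin{lemma}\label{dense}
Representations with algebraic entries and $\dl=0$ are dense in $\mathcal A$.
\end{lemma}

\begin{proof}
The variety $X=\operatorname{Hom}(\Sigma,\operatorname{GL}_3)$ is irreducible and rational over $\mathbb Q$. This is clear for free groups, and is proved in \cite{RBC} for surface groups. Absolutely irreducible representations are smooth points of $X$. So by weak approximation, any pair of absolutely irreducible real representations can be approximated by a point of $X(\mathbb Q(\sqrt2))$ and its Galois conjugate.

Let $\pi_0\in\mathcal A$. Let $\pi_1$ be a convex cocompact Fuchsian representation of $\Sigma$ into $\operatorname{SO}(2,1)$. Its limit set lies on a conic, so no three of its limit points are collinear. This property, $(1,1,2)$-hyperconvexity, is open \cite{PSW1}.

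Choose $\pi\in X(\mathbb Q(\sqrt2))$ close to $\pi_0$, with conjugate $\pi'$ close to $\pi_1$. Divide each by the real cube root of its determinant. This gives representations into $\SL_3(\R)$ with algebraic entries, and it does not change their invariant lines.

Suppose that a non-elementary subgroup $H$ preserves a line under $\pi$. Applying an automorphism of $\mathbb C$, we see that it preserves a complex line under $\pi'$. This line is real, because non-trivial elements have distinct real eigenvalues. By Lemma \ref{stab} it contains infinitely many limit points of $\pi'$, a contradiction. So all stabilizers of lines under $\pi$ are elementary, and $\dl=0$.
\end{proof}

\subsection*{Proof of Theorem \ref{generic}}
Consider the set of representations in $\mathcal A$ that satisfy \eqref{S}. It is open by Lemma \ref{open}. By Propositions \ref{closing} and \ref{bounded}(2), it contains the dense set of Lemma \ref{dense}. Its members satisfy \eqref{sull} by Propositions \ref{SN} and \ref{frost}. \qed

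\subsection*{Proof of Theorem \ref{slices}}
A line containing two points of $\La$ is not of the form $T_y$. By compactness, it is uniformly transverse to $T_y$ at its points $y\in\La$. So by Lemma \ref{cover}, every line meets $\La$ in a set of upper box dimension at most $\sigma$.

In part (1), $\Ga$ is non-resonant, so $\sigma=s-1$. Projection from $V$ is given by a pencil function whose denominator vanishes on $T_V$. This function is uniformly regular on $F$, since $y\notin T_V$ and $V\notin T_y$ for $y\in F$. So Proposition \ref{bounded}(3) applies.

In part (2), either $\sigma\le\dl$, or $\sigma=s-1$ by Propositions \ref{closing} and \ref{bounded}(1). \qed

\begin{thebibliography}{99}
\bibitem{Ba} B. B\'ar\'any, \emph{Hausdorff measure of dominated planar self-affine sets with large dimension}, preprint.
\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019).
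\bibitem{BKY} B. B\'ar\'any, A. K\"aenm\"aki and H. Yu, \emph{Finer geometry of planar self-affine sets}, preprint (2021).
\bibitem{BS} R. Bowen and C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES 50 (1979).
\bibitem{CT} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).
\bibitem{DK} S. Dey and M. Kapovich, \emph{Patterson--Sullivan theory for Anosov subgroups}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{DKO} S. Dey, D. M. Kim and H. Oh, \emph{Ahlfors regularity of Patterson--Sullivan measures of Anosov groups and applications}, arXiv preprint (2024).
\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem{DJ} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).
\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
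\bibitem{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, preprint (2023).
\bibitem{KO} D. M. Kim and H. Oh, \emph{Global shadow estimates and Hausdorff measure criteria in higher rank}, arXiv:2606.19779.
\bibitem{LPX} J. Li, W. Pan and D. Xu, \emph{On the dimension of limit sets on $\PP(\R^3)$ via stationary measures: the theory and applications}, arXiv:2311.10265.
\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, \emph{Dimension of affine iterated function systems on $\R^d$}, arXiv:2610.15485.
\bibitem{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231 (2023).
\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{PSW1} M. B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Conformality for a robust class of non-conformal attractors}, J. Reine Angew. Math. 774 (2021).
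\bibitem{PSW2} M. B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. 27 (2023).
\bibitem{RBC} A. Rapinchuk, V. Benyash-Krivetz and V. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. 93 (1996).
\bibitem{Se} C. Series, \emph{Geometrical Markov coding of geodesics on surfaces of constant negative curvature}, Ergodic Theory Dynam. Systems 6 (1986).
\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
\bibitem{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).
\bibitem{Wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).
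\end{thebibliography}

\end{document}
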